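\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{Neumann spectra of convex bodies in quantum polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{assumption}{Assumption}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fold}{\operatorname{fold}}

\begin{document}

\begin{abstract}
We prove that the first $k$ Neumann eigenvalues of an arbitrary convex body in $\R^n$ given by a membership oracle, and in particular its Poincar\'e constant, can be computed to relative accuracy $\eps$ by a quantum algorithm in time polynomial in $n$, $k$, $1/\eps$ and the logarithm of the aspect ratio of the body.
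\end{abstract}

\maketitle

\section{Introduction}

Convex bodies of high dimension appear throughout optimization, statistics and counting, and they are often known only through a test for membership. Although a fine grid in such a body has exponentially many points, Dyer, Frieze and Kannan \cite{DFK} showed that its volume can be computed to any relative accuracy in polynomial time. One may ask the same question about the spectrum of the Neumann Laplacian. The reciprocal of the first positive eigenvalue is the Poincar\'e constant of the body, which is the relaxation time of reflected Brownian motion and governs the cost of the standard sampling algorithms. The next eigenvalues describe the remaining slow modes.

The available classical methods are either accurate or fast. Graph Laplacians on fine nets approximate the spectrum with explicit error bounds, on closed manifolds \cite{BIK} and under the Neumann condition \cite{Lu}, but the size of the matrices is exponential in the dimension. General estimators for the spectral gap of a Markov chain do not help, since their cost grows as a power of the number of states (see \cite{CHS} and the references there). The fast method rests on the conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS}, which was proved recently (see \cite{BKL,BaKa}). It determines the Poincar\'e constant up to a universal factor from the covariance matrix, which can be estimated by sampling. This factor cannot be removed even for an interval, and the theorem concerns only the first eigenvalue.

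A quantum computer can handle sparse matrices of exponential size, but phase estimation finds an eigenvalue only if it is supplied with a vector correlated with the eigenvector \cite{Ki,AL}. For a ground state, such a vector can be obtained by slowly deforming the operator. This was done by Papageorgiou and Petras \cite{PP} and by Lee \cite{Lee} for Schr\"odinger operators with convex potentials. In particular, Lee computes the lowest Dirichlet eigenvalue of a polytope in time polynomial in the dimension, the number of facets, the radius and the inverse accuracy. For excited states, Hadfield and Papageorgiou \cite{HP} treat a constant number of levels, without multiplicities, of bounded perturbations of the Laplacian on a cube, where the unperturbed eigenfunctions are explicit. In the Neumann problem the ground state is constant, so every eigenvalue of interest is an excited one. Moreover, these eigenvalues may cross when the body is deformed.

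In this paper we give a quantum algorithm which computes the first $k$ Neumann eigenvalues of any convex body, with multiplicities, in time polynomial in the dimension $n$, in $k$ and in the inverse accuracy $1/\eps$. It needs no trial vectors, no smoothness of the boundary and no separation between the eigenvalues. We know of no algorithm in the literature, classical or quantum, which is polynomial in $n$ and $1/\eps$ even for $k=1$.

Convexity is essential: for a union of two convex sets, exponentially many quantum queries are needed (Example \ref{ex}). We do not prove a lower bound for classical randomized algorithms on convex bodies, and we leave open whether they can achieve the same result. No attempt is made to optimize the degrees of the polynomials.

\begin{definition}
For integers $n,R\geqslant 2$, let $\mathcal{K}_n(R)$ be the class of compact convex sets $K\subset\R^n$ with $B(1)\subset K\subset B(R)$, where $B(r)$ is the ball of radius $r$ around the origin. A membership oracle for $K$ returns $1_K(x)$ at rational points $x$, and it may be queried in superposition. The eigenvalues of $-\Delta$ on $K$ with the Neumann condition, repeated according to multiplicity, are denoted by $0=\lambda_0(K)<\lambda_1(K)\leqslant\lambda_2(K)\leqslant\cdots$.
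\end{definition}

All spectra below are indexed from $0$ in the same way. We say that an algorithm computes $\lambda_1,\dots,\lambda_k$ \emph{to relative accuracy} $\eps$ if it outputs numbers $\widehat\lambda_j$ with $|\widehat\lambda_j-\lambda_j|\leqslant\eps\lambda_j$ for all $1\leqslant j\leqslant k$. Its \emph{cost} is the total number of oracle calls, elementary quantum gates and classical bit operations.

\begin{theorem}\label{main}
There is a quantum algorithm which, given $n,R,k$, $\eps\in(0,1)$ and a membership oracle for $K\in\mathcal{K}_n(R)$, computes $\lambda_1(K),\dots,\lambda_k(K)$ to relative accuracy $\eps$ with probability at least $2/3$. Its cost is polynomial in $n$, $k$, $1/\eps$ and $\log R$.
\end{theorem}

\begin{remark}
Since $R$ enters only through its logarithm, the body may be exponentially thin in some directions. For a bounded full-dimensional polytope given by rational inequalities, linear programming provides the required inner and outer balls. The cost is then polynomial in $k$, $1/\eps$ and the length of the input.
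\end{remark}

The proof passes through log-concave weights on the cube $Q=[-\frac12,\frac12]^n$. For a Lipschitz function $V$ and coefficients $1=a_1\leqslant a_2\leqslant\cdots\leqslant a_n$, put
\begin{equation}\label{form}
\|f\|^2=\int_Q|f|^2e^{-V}dx,\qquad \E(f)=\sum_{i=1}^n a_i\|\partial_if\|^2,\qquad f\in H^1(Q).
\end{equation}
The associated operator is $L=-\sum_i a_i(\partial_i^2-\partial_iV\,\partial_i)$ with the Neumann condition, and we denote its eigenvalues by $\lambda_j(V,a)$. When all $a_i=1$, the operator $-L$ generates the reflected Langevin diffusion with stationary density proportional to $e^{-V}$.

\begin{theorem}\label{main2}
Let $U:\R^n\to\R$ be convex and $G$-Lipschitz with $U(0)=0$ and $G\geqslant1$, given by an oracle which evaluates it to any requested precision, and let the $a_i$ be rational. There is a quantum algorithm which computes $\lambda_1(U,a),\dots,\lambda_k(U,a)$ to relative accuracy $\eps$ with probability at least $2/3$. Its cost is polynomial in $n$, $k$, $1/\eps$, $G$ and the bit length of $a$.
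\end{theorem}

After discretization, convexity is used through a single matrix inequality. Let $B_1,\dots,B_n$ be complex $2^q\times2^q$ matrices and $H=\sum_iB_i^*B_i$. In our application $B_i$ is a difference quotient in the $i$-th direction and $H$ is a graph Laplacian.

\begin{assumption}
There are known numbers $0<t\leqslant1\leqslant\Lambda$ with the following properties.\\
$(1)$ $\lambda_0(H)=0$, $\lambda_1(H)\geqslant t/2$ and $\lambda_k(H)\leqslant\Lambda-1$. Denote by $\psi_0$ a unit vector in the kernel of $H$.\\
$(2)$ Every unit vector $u\perp\psi_0$ with $\langle u,Hu\rangle\leqslant\Lambda$ satisfies
\begin{equation}\label{lower}
\sum_{i=1}^n\langle B_iu,(H+t)^{-1}B_iu\rangle\geqslant1-\frac{t}{10\Lambda}.
\end{equation}
\end{assumption}

The model is the harmonic oscillator with level spacing $t$. Its annihilation operators $B_i$ lower the energy by exactly $t$, and the left side of (\ref{lower}) equals $1$. For this reason we call the $B_i$ \emph{lowering operators}.

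\begin{theorem}\label{main3}
Suppose that the Assumption holds, that $\|H\|\leqslant\beta$ with $\beta\geqslant1$, and that each $B_i$ has at most $s$ nonzero entries in every row and column. Suppose we have an oracle listing these entries for any given row or column, and a procedure preparing $\psi_0$. Then a quantum algorithm computes $\lambda_1(H),\dots,\lambda_k(H)$ to relative accuracy $\eps$ with probability at least $9/10$. Its cost, including the number of copies of $\psi_0$, is polynomial in $n,q,s,\beta,k,\Lambda,1/t$ and $1/\eps$.
\end{theorem}

\subsection*{Ideas of the proof}

Adding $t|x|^2/2$ to the potential, with $t$ polynomially small, hardly changes the spectrum. By Bochner's formula, differentiation then lowers the Rayleigh quotient of every eigenfunction by at least $t$. The continuous version of (\ref{lower}) expresses this fact. It is a form of the Helffer--Sj\"ostrand inequality \cite{HS} and of the $H^{-1}$ inequality of Klartag \cite{Kl} and Barthe--Klartag \cite{BK}. The last two papers use Bochner's formula to show that the first eigenvalue has multiplicity at most $n$, and Lemma \ref{count} adapts their dimension count. Two difficulties remain.

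$(1)$ One would like to build the eigenvectors level by level, applying the $B_i^*$ and projecting. Each level succeeds only with polynomially small probability, so this recursion may have exponential cost. We instead fix an energy $E$ and run a random walk by unitaries inside the spectral subspace of $[0,E]$, in the spirit of quantum Metropolis sampling \cite{TOVPV}. As in the quantum Cheeger inequality of Hastings \cite{Ha}, slow mixing would produce an almost invariant subspace which is almost orthogonal to $\psi_0$. The vector of least energy in that subspace could not be lowered, contradicting (\ref{lower}). Hence the walk quickly reaches the uniform mixture of all eigenvectors below $E$. For ground states, a related use of the absence of local minima appears in \cite{CHPZ}.

$(2)$ The matrix $H$ must have polynomially bounded norm, so no constant in the discretization may be exponential in $n$. We compare discrete and continuous energies through an averaging operator and a smoothing operator as in \cite{BIK}, and we reflect the smoothing kernel at the boundary as in \cite{Lu}. On a cube the reflected kernel preserves Lebesgue measure exactly, even at the corners. This gives polynomial constants, and the same two operators carry the Bochner inequality to the graph. Thin directions of the body give exponentially large $a_i$, and we show that these can be truncated.

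Section 2 contains the estimates for weights on the cube and for their graph Laplacians. The random walk is analyzed in Section 3, and Theorem \ref{main3} follows in Section 4. Theorems \ref{main} and \ref{main2} are deduced in Section 5. The letters $c,C$ stand for positive absolute constants.

\section{Log-concave weights on the cube}

Throughout this section $0<t\leqslant1\leqslant G$, the function $V-t|x|^2/2$ is convex and Lipschitz on $\R^n$, and $V$ is $G$-Lipschitz on $Q$. Norms and inner products without a subscript refer to the weight $e^{-V}$, as in (\ref{form}). Functions may be complex valued. Note that $\|\nabla f\|^2\leqslant\E(f)$.

We first record an upper bound for the eigenvalues. The logarithm of the marginal density of $x_1$ is $G$-Lipschitz, so this density varies by a factor of at most $e$ on an interval of length $1/G$. Using the first $k+1$ Dirichlet sine functions of that interval in the min-max principle, we get
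\begin{equation}\label{apriori}
\lambda_k(V,a)\leqslant\Lambda_0:=27(k+1)^2G^2.
\end{equation}
The next lemma is the integrated Bochner formula.

\begin{lemma}\label{bochner}
Every $\varphi$ in the domain of $L$ belongs to $H^2(Q)$, and
$$\sum_ia_i\,\E(\partial_i\varphi)+t\sum_ia_i^2\|\partial_i\varphi\|^2\leqslant\|L\varphi\|^2.$$
In particular, $\lambda_1(V,a)\geqslant t$.
\end{lemma}

\begin{proof}
We may take $\varphi$ real. Suppose first that $V$ is smooth and that $\varphi$ is a finite combination of the functions $\prod_i\cos(\pi m_i(x_i+\frac12))$. Put $w_i=\partial_i\varphi$ and $\partial_i^*=-\partial_i+\partial_iV$, so that $L\varphi=\sum_ia_i\partial_i^*w_i$. Two integrations by parts give
$$\langle\partial_i^*w_i,\partial_j^*w_j\rangle=\langle w_i,\partial_j^*\partial_iw_j+(\partial_i\partial_jV)w_j\rangle=\|\partial_i\partial_j\varphi\|^2+\langle w_i,(\partial_i\partial_jV)w_j\rangle.$$
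There are no boundary terms, because on the faces $x_j=\pm\frac12$ we have $w_j=0$ and $\partial_iw_j=0$ for $i\neq j$. Multiply by $a_ia_j$, sum, and use $\nabla^2V\geqslant t$. The resulting inequality extends to Lipschitz $V$ by mollification.

Now let $\varphi$ be in the domain of $L$. Testing the equation against $e^V\psi$ with $\psi\in H^1(Q)$ shows that $\varphi$ solves the unweighted Neumann problem
$$-\sum_ia_i\partial_i^2\varphi=L\varphi-\sum_ia_i\,\partial_iV\,\partial_i\varphi\in L^2(Q).$$
Hence its cosine series converges in $H^2(Q)$, and the inequality passes to the limit. For an eigenfunction with eigenvalue $\lambda$, it gives $t\lambda\leqslant\lambda^2$.
\end{proof}

Large coefficients can be truncated by averaging over sections. This is the usual method for thin domains; see for instance \cite{Hu}, where the constants are exponential in $n$.

\begin{lemma}\label{cap}
Let $\eps\in(0,1)$, $\alpha=(10G/t\eps)^2\Lambda_0$ and $a_i'=\min(a_i,\alpha)$. Then for $j\leqslant k$,
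$$\lambda_j(V,a')\leqslant\lambda_j(V,a)\leqslant(1+\eps)\lambda_j(V,a').$$
\end{lemma}

\begin{proof}
The first inequality is clear. Write $x=(y,z)$, where $z$ consists of the coordinates with $a_i>\alpha$, and denote by a bar the average over $z$ with the weight $e^{-V(y,\cdot)}$. Put $\lambda=\lambda_j(V,a')\leqslant\Lambda_0$, and let $f$ be a unit vector in the span of the first $j+1$ eigenfunctions for $(V,a')$.

Lemma \ref{bochner} gives $t\alpha^2\|\nabla_zf\|^2\leqslant\lambda^2$. Applied on each section with unit coefficients, it also gives the Poincar\'e inequality $t\|f-\overline f\|^2\leqslant\|\nabla_zf\|^2$. Therefore
$$\|f-\overline f\|\leqslant\frac{\lambda}{t\alpha}\leqslant\frac{\eps}{10}.$$
The function $\overline f$ does not depend on $z$, and for the other coordinates
$$\partial_i\overline f=\overline{\partial_if}-\overline{(f-\overline f)\,\partial_iV}.$$
Since averaging is a contraction, the energy of $\overline f$ with the original coefficients satisfies
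$$\E(\overline f)^{1/2}\leqslant\sqrt\lambda+\sqrt\alpha\,G\,\|f-\overline f\|\leqslant\Big(1+\frac{\eps}{10}\Big)\sqrt\lambda.$$
The functions $\overline f$ thus form a space of dimension $j+1$ on which the Rayleigh quotient is at most $(1+\eps)\lambda$.
\end{proof}

\subsection*{The graph Laplacian}

Let $1/h$ be a power of $2$, and assume that
$$\sigma:=5G\sqrt n\,h\leqslant\frac1{20}.$$
Divide $Q$ into cells of side $h$, and let $X$ be the set of their centers. We identify functions on $X$ with functions on $Q$ which are constant on each cell. Let $\widetilde V$ be any function on $X$ with $|\widetilde V-V|\leqslant h$ on $X$. Define
$$D_iu(x)=\frac{u(x+he_i)-u(x)}{h}\quad\text{if }x+he_i\in Q,\qquad D_iu(x)=0\quad\text{otherwise},$$
and
$$\|u\|_X^2=\int_Q|u|^2e^{-\widetilde V}dx,\qquad\E_X(u)=\sum_ia_i\|D_iu\|_X^2.$$
The graph Laplacian is $H=\sum_ia_iD_i^*D_i$, where the adjoint is taken in $\langle\cdot,\cdot\rangle_X$.

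Call a positivity preserving linear operator $T$ a \emph{local average} if $T1\leqslant1$, if $\int_QTf\,dx\leqslant\int_Qf\,dx$ for $f\geqslant0$, and if $Tf(x)$ depends only on the values of $f$ within distance $2\sqrt n\,h$ of $x$. The values of $V$ or $\widetilde V$ at two points within this distance differ by at most $\sigma$. Since $|Tf|^2\leqslant T|f|^2$, a local average satisfies
\begin{equation}\label{jensen}
\|Tf\|^2\leqslant e^{\sigma}\|f\|^2,
\end{equation}
and here the norm on either side, or on both, may be replaced by $\|\cdot\|_X$.

Let $Pf$ be the unweighted mean of $f$ on each cell. Let $\fold:\R^n\to Q$ be the map given by repeated reflection in the faces of $Q$, and set
$$S_if(x)=\frac1h\int_{-h/2}^{h/2}f\big(\fold(x+\theta e_i)\big)\,d\theta,\qquad I=S_1\cdots S_n,\qquad I_i=\prod_{j\neq i}S_j.$$
The operator $S_i$ convolves the even periodic extension of $f$ with an even kernel. Hence the $S_i$ commute, are symmetric with respect to Lebesgue measure on $Q$, and preserve integrals. In particular, $P$ and the products of distinct $S_i$ are local averages.

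\begin{lemma}\label{compare}
For $f\in H^1(Q)$ and a function $u$ on $X$, the following hold.\\
$(1)$ $\|f-Pf\|\leqslant\sigma\|\nabla f\|$ and $\E_X(Pf)\leqslant e^\sigma\E(f)$.\\
$(2)$ $\|u-Iu\|\leqslant\sigma\,\E_X(u)^{1/2}$ and $\E(Iu)\leqslant e^\sigma\E_X(u)$.\\
$(3)$ $|\langle\partial_iIu,f\rangle-\langle D_iu,Pf\rangle_X|\leqslant3\sigma\|D_iu\|_X(\|f\|+\|\nabla f\|)$.
\end{lemma}

\begin{proof}
(1) The first bound is the Poincar\'e inequality on each cell. For the second, note that $D_iPf=PT(\partial_if)$, where $Tg(x)=\int_0^1g(x+\theta he_i)\,d\theta$ if $x+he_i\in Q$ and $Tg(x)=0$ otherwise. The operator $PT$ is a local average, so (\ref{jensen}) applies.

(2) Put $\tau_ig(x)=g(x-\frac h2e_i)$ if $x-\frac h2e_i\in Q$, and $\tau_ig(x)=0$ otherwise. In the variable $x_i$, the function $S_iu$ interpolates linearly between neighboring centers and is constant on the two outer half cells. Hence
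$$\partial_iS_iu=\tau_iD_iu,\qquad|S_iu-u|\leqslant\tfrac h2\,\tau_i|D_iu|.$$
The identity gives $\partial_iIu=I_i\tau_iD_iu$, and the energy bound follows from (\ref{jensen}). From $Iu-u=\sum_iS_1\cdots S_{i-1}(S_iu-u)$ we get
$$\|Iu-u\|\leqslant\tfrac h2e^{\sigma/2}\sum_i\|D_iu\|_X\leqslant\sigma\,\E_X(u)^{1/2}.$$

(3) Let $g=fe^{-V}$. Let $z$ be a random vector with $z_i=h/2$, whose other coordinates are independent and uniform in $[-\frac h2,\frac h2]$. By the symmetry of $I_i$,
$$\langle\partial_iIu,f\rangle=\int_Q\overline{D_iu(x)}\;\mathbb{E}\,g(\fold(x+z))\,dx,$$
where the bar now denotes complex conjugation. For almost every $x$ with $x+he_i\in Q$,
$$|\mathbb{E}\,g(\fold(x+z))-g(x)|\leqslant\frac{\sqrt n\,h}{2}\,T'|\nabla g|(x),\qquad T'F(x):=\int_0^1\mathbb{E}\,F(\fold(x+\theta z))\,d\theta.$$
Set $T'F(x)=0$ at the other points. Then $T'$ is a local average, since for each $\theta$ it is composed of a shift inside $Q$ in direction $i$ and of reflected even convolutions in the other directions. Moreover, $|\nabla g|\leqslant(|\nabla f|+G|f|)e^{-V}$. By (\ref{jensen}), replacing $\mathbb{E}\,g(\fold(x+z))$ by $g(x)$ changes the integral by at most
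$$\frac{\sqrt n\,h}{2}\,e^{3\sigma/2}\|D_iu\|_X(\|\nabla f\|+G\|f\|)\leqslant\sigma\|D_iu\|_X(\|f\|+\|\nabla f\|).$$
Replacing $e^{-V}$ by $e^{-\widetilde V}$ changes it further by at most $2\sigma\|D_iu\|_X\|f\|$. What remains is $\langle D_iu,Pf\rangle_X$, because $D_iu$ and $\widetilde V$ are constant on each cell.
\end{proof}

\begin{lemma}\label{spectra}
Suppose $\Lambda\geqslant1$, $\sigma\sqrt\Lambda\leqslant1/20$ and $\lambda_j(V,a)\leqslant\Lambda$. Then $X$ has more than $j$ points, and
$$|\lambda_j(H)-\lambda_j(V,a)|\leqslant C\sigma\sqrt\Lambda\;\lambda_j(V,a).$$
\end{lemma}

\begin{proof}
On the span of the first $j+1$ eigenfunctions of $L$, Lemma \ref{compare}(1) gives $\|Pf\|_X\geqslant e^{-\sigma/2}(1-\sigma\sqrt\Lambda)\|f\|$. So $P$ is injective there, and by the min-max principle
$$\lambda_j(H)\leqslant e^{2\sigma}(1-\sigma\sqrt\Lambda)^{-2}\lambda_j(V,a)\leqslant2\Lambda.$$
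On the span of the first $j+1$ eigenvectors of $H$, Lemma \ref{compare}(2) now gives $\|Iu\|\geqslant(1-2\sigma\sqrt\Lambda)\|u\|_X$. Hence $\lambda_j(V,a)\leqslant e^\sigma(1-2\sigma\sqrt\Lambda)^{-2}\lambda_j(H)$.
\end{proof}

The last lemma of this section shows that the difference quotients are lowering operators.

\begin{lemma}\label{HS}
Let $\Lambda\geqslant1$. If $\|u\|_X=1$, $\langle u,1\rangle_X=0$ and $\E_X(u)\leqslant\Lambda$, then
$$\sum_ia_i\langle D_iu,(H+t)^{-1}D_iu\rangle_X\geqslant1-15\sigma\sqrt{\Lambda/t}.$$
\end{lemma}

\begin{proof}
We may assume that the right side is positive. Let $f=Iu-b$, where the constant $b$ is chosen so that $\langle f,1\rangle=0$. Since $\|u-b\|_X\geqslant1$, Lemma \ref{compare}(2) gives
$$\|f\|\geqslant e^{-\sigma/2}-\sigma\sqrt\Lambda\geqslant1-2\sigma\sqrt\Lambda>0.$$
Solve $L\varphi=f/\|f\|$ and put $w_i=\partial_i\varphi$. By the weak form of this equation and by Lemma \ref{bochner},
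\begin{equation}\label{dual}
\sum_ia_i\langle\partial_iIu,w_i\rangle=\|f\|,\qquad\sum_ia_i\big(\E(w_i)+t\|w_i\|^2\big)\leqslant1.
\end{equation}
In particular, $\sum_ia_i(\|w_i\|+\|\nabla w_i\|)^2\leqslant2/t$. Lemma \ref{compare}(3) and the Cauchy--Schwarz inequality yield
$$\Big|\sum_ia_i\langle D_iu,Pw_i\rangle_X\Big|\geqslant\|f\|-3\sigma\sqrt{2\Lambda/t}\geqslant1-7\sigma\sqrt{\Lambda/t}.$$
By Lemma \ref{compare}(1), (\ref{jensen}) and (\ref{dual}),
$$\sum_ia_i\langle Pw_i,(H+t)Pw_i\rangle_X\leqslant e^\sigma.$$
Apply the Cauchy--Schwarz inequality to the vectors $(H+t)^{-1/2}D_iu$ and $(H+t)^{1/2}Pw_i$. It shows that the sum in the lemma is at least $e^{-\sigma}(1-7\sigma\sqrt{\Lambda/t})^2$, which implies the claim.
\end{proof}

\section{Hamiltonians with lowering operators}

In this section $H=\sum_iB_i^*B_i$ satisfies the Assumption, and $\|H\|\leqslant\beta$ with $\beta\geqslant1$. Let $\Pi_E$ be the spectral projection of $H$ for $(-\infty,E]$, and let $N(E)$ be its rank. Note that $\sum_i\|B_iu\|^2=\langle u,Hu\rangle$, so that $B_i\psi_0=0$ and $\|B_i\|\leqslant\beta$. We first show that the counting function cannot grow abruptly.

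\begin{lemma}\label{count}
For $E\leqslant\Lambda$, one has $N(E)\leqslant1+nN(E-t/2)$.
\end{lemma}

\begin{proof}
Otherwise, by counting dimensions, the range of $\Pi_E$ contains a unit vector $u\perp\psi_0$ with $\Pi_{E-t/2}B_iu=0$ for all $i$. For this vector
$$\sum_i\langle B_iu,(H+t)^{-1}B_iu\rangle\leqslant\frac{E}{E+t/2}\leqslant1-\frac t{3\Lambda},$$
which contradicts (\ref{lower}).
\end{proof}

Fix $E\in[0,\Lambda]$. Write $\Pi=\Pi_E$ and $N=N(E)$, and let $W$ be the range of $\Pi$. Consider the following list $\mathcal{A}$ of $2n+2$ Hermitian matrices, each of norm at most $\beta$:
$$H,\qquad\Pi_0,\qquad\frac{B_j+B_j^*}{2},\qquad\frac{B_j-B_j^*}{2\mathrm{i}}\qquad(j=1,\dots,n).$$
The main step is that their compressions to $W$ have no common almost invariant subspace.

\begin{lemma}\label{irred}
Let $\eta=t^2/(10n\Lambda)$, and let $p$ be the orthogonal projection onto a nonzero proper subspace of $W$. Then $\|(\Pi-p)Ap\|\geqslant\eta$ for some $A\in\mathcal{A}$.
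\end{lemma}

\begin{proof}
Suppose that all these norms are less than $\eta$. This hypothesis is unchanged when $p$ is replaced by $\Pi-p$, so we may assume $\|p\psi_0\|^2\leqslant1/2$. For $A=\Pi_0$ it reads $\|(\Pi-p)\psi_0\|\,\|p\psi_0\|<\eta$, whence $\|p\psi_0\|^2\leqslant2\eta^2$.

Let $u$ minimize $\langle u,Hu\rangle$ among the unit vectors in the range of $p$, and let $\lambda\leqslant E$ be the minimum. The vector $u'=u-\Pi_0u$ lies in $W$, is orthogonal to $\psi_0$, and satisfies $\|u'\|^2\geqslant1-2\eta^2$ and $B_iu'=B_iu$. By (\ref{lower}),
\begin{equation}\label{below}
\sum_i\langle B_iu,(H+t)^{-1}B_iu\rangle\geqslant\Big(1-\frac t{10\Lambda}\Big)(1-2\eta^2).
\end{equation}

To bound the same sum from above, put $H'=pHp+(1-p)H(1-p)\geqslant0$. Since $H$ commutes with $\Pi$, we have $\|H-H'\|=\|(\Pi-p)Hp\|<\eta$, and so
$$H+t\geqslant(1-\eta/t)(H'+t).$$
The matrix $H'$ is block diagonal with respect to $p$, $\Pi-p$ and $1-\Pi$. Its first block is at least $\lambda$ by the choice of $u$, and its third block is at least $E\geqslant\lambda$. Hence
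$$(H'+t)^{-1}\leqslant\frac1{\lambda+t}+\frac1t(\Pi-p).$$
We also have $\sum_i\|B_iu\|^2=\lambda$ and $\|(\Pi-p)B_iu\|\leqslant2\eta$. Therefore
\begin{equation}\label{above}
\Big(1-\frac\eta t\Big)\sum_i\langle B_iu,(H+t)^{-1}B_iu\rangle\leqslant\frac\lambda{\lambda+t}+\frac{4n\eta^2}t\leqslant1-\frac t{2\Lambda}+\frac{4n\eta^2}t.
\end{equation}
Together, (\ref{below}) and (\ref{above}) give
$$\frac t{2\Lambda}\leqslant\frac t{10\Lambda}+\frac\eta t+\frac{6n\eta^2}t\leqslant\frac{3t}{10\Lambda},$$
a contradiction.
\end{proof}

For $A\in\mathcal{A}$, let $A_W$ be the restriction of $\Pi A\Pi$ to $W$. One step of the walk chooses $A\in\mathcal{A}$ and a sign uniformly at random, and applies the unitary $\exp(\pm\mathrm{i}A_W/2\beta)$. On density matrices it acts by
\begin{equation}\label{walk}
\Phi_E(\rho)=\frac1{2(2n+2)}\sum_{A\in\mathcal{A}}\sum_{\pm}e^{\pm\mathrm{i}A_W/2\beta}\,\rho\,e^{\mp\mathrm{i}A_W/2\beta}.
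\end{equation}
We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace norm and the Hilbert--Schmidt norm.

\begin{lemma}\label{mix}
For every density matrix $\rho$ on $W$ and every integer $m\geqslant0$,
$$\Big\|\Phi_E^m(\rho)-\frac\Pi N\Big\|_1\leqslant\sqrt N\exp\Big(-\frac{\eta^2m}{64\,n\beta^2N^3}\Big).$$
\end{lemma}

\begin{proof}
Assume $N\geqslant2$. The map $\mathcal{C}_A:Y\mapsto[A_W,Y]/2\beta$ is self-adjoint for the Hilbert--Schmidt inner product, with spectrum in $[-1,1]$, and $\Phi_E$ is the average of the maps $\cos\mathcal{C}_A$. Since $0\leqslant\cos y\leqslant1-y^2/4$ on $[-1,1]$, the map $\Phi_E$ is positive semidefinite and
\begin{equation}\label{dirichlet}
\langle Y,Y-\Phi_E(Y)\rangle\geqslant\frac1{64\,n\beta^2}\sum_{A\in\mathcal{A}}\|[A_W,Y]\|_2^2.
\end{equation}
Let $Y$ be Hermitian and traceless on $W$ with $\|Y\|_2=1$. Its eigenvalues $y_1\leqslant\cdots\leqslant y_N$ satisfy $y_N-y_1\geqslant N^{-1/2}$, so two consecutive ones differ by at least $N^{-3/2}$. Let $p$ be the spectral projection of $Y$ below this gap, and take $A$ from Lemma \ref{irred}. In an eigenbasis of $Y$,
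$$\|[A_W,Y]\|_2^2=\sum_{j,l}|A_{jl}|^2(y_j-y_l)^2\geqslant N^{-3}\|(\Pi-p)Ap\|_2^2\geqslant N^{-3}\eta^2.$$
By (\ref{dirichlet}), the norm of $\Phi_E$ on traceless Hermitian matrices is at most $1-\eta^2/(64n\beta^2N^3)$. It remains to note that $\Phi_E(\Pi)=\Pi$, that $\|\rho-\Pi/N\|_2\leqslant1$, and that $\|\cdot\|_1\leqslant\sqrt N\|\cdot\|_2$ on $W$.
\end{proof}

\section{Proof of Theorem \ref{main3}}

Call an operation \emph{efficient} if it can be carried out with error at most $\xi$ at a cost polynomial in $1/\xi$ and in the parameters of Theorem \ref{main3}. Errors add under composition. Hence a polynomially long sequence of efficient operations is efficient, and it may be analyzed as if each operation were exact.

\subsection*{Implementation of the walk}

We use two standard results.

(a) \emph{Sparse simulation} \cite{AT,BACS}. Let $A$ be a Hermitian matrix on $q$ qubits with at most $s'$ nonzero entries in each row, listed by an oracle. Then the controlled unitary $e^{\mathrm{i}\tau A}$ can be implemented with error $\xi$ at a cost polynomial in $q$, $s'$, $|\tau|\|A\|$ and $1/\xi$. This applies to every member of $\mathcal{A}$ except $\Pi_0$.

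(b) \emph{Phase estimation} \cite{Ki,AL}. Using (a) for $H$, at a cost which is also polynomial in $1/\gamma$, one can implement a unitary which leaves every eigenvector of $H$ unchanged and writes an estimate of its eigenvalue in a second register. The estimate has error less than $\gamma$ with probability at least $1-\xi$.

\begin{lemma}\label{implement}
If $E\in[0,\Lambda]$ is at distance at least $\gamma$ from the spectrum of $H$, where $1/\gamma$ is polynomially bounded, then $\Phi_E$ is efficient.
\end{lemma}

\begin{proof}
Run phase estimation, multiply by a fixed phase if the estimate exceeds $E$, and undo the phase estimation. This implements the reflection $Z=2\Pi_E-1$. With the threshold $t/4$ in place of $E$, the same method implements $e^{\mathrm{i}\tau\Pi_0}$. For $A\in\mathcal{A}$ we have
$$\tfrac12(A+ZAZ)=\Pi_EA\Pi_E+(1-\Pi_E)A(1-\Pi_E).$$
This matrix preserves $W$ and restricts to $A_W$ there. By the Lie--Trotter formula, for $\tau=\pm1/2\beta$,
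$$\big\|e^{\mathrm{i}\tau(A+ZAZ)/2}-\big(e^{\mathrm{i}\tau A/2l}\,Z\,e^{\mathrm{i}\tau A/2l}\,Z\big)^l\big\|\leqslant\frac Cl.$$
So each unitary in (\ref{walk}) is efficient.
\end{proof}

\subsection*{Choice of the energy levels}

We do not know $\lambda_k=\lambda_k(H)$ in advance, and $N(E)$ may be very large once $E$ is well above it. We therefore raise the energy in small steps. Put
$$\gamma=\frac t{1500\,n^2k},\qquad E_l=\frac{(l+\theta)t}2\quad(l=0,1,2,\dots),$$
where $\theta$ is uniformly distributed on a dyadic grid in $[0,1)$ of spacing at most $\gamma/t$. Let $l_*$ be the first index with $E_{l_*}\geqslant\lambda_k$. Then $E_{l_*}<\lambda_k+t/2\leqslant\Lambda$, so $l_*\leqslant2\Lambda/t$. Since $N(E)\leqslant k$ for $E<\lambda_k$, Lemma \ref{count} gives
\begin{equation}\label{Nstar}
N(E_l)\leqslant N_*:=1+nk\qquad\text{for }l\leqslant l_*.
\end{equation}
Applied twice, the same lemma shows that at most $1+n+n^2k\leqslant3n^2k$ eigenvalues are less than $\lambda_k+t$. Each of them lies within $\gamma$ of some $E_l$ with probability at most $5\gamma/t$. Thus, with probability at least $99/100$, all of $E_0,\dots,E_{l_*}$ are at distance at least $\gamma$ from the spectrum. We condition on this event.

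\begin{proof}[Proof of Theorem \ref{main3}]
The algorithm runs through the stages $l=0,1,\dots,\lfloor2\Lambda/t\rfloor$ until it stops. At stage $l$ it repeats the following experiment independently: prepare $\psi_0$, apply $\Phi_{E_l}^m$, and measure the energy by phase estimation with accuracy $\eps t/10$.

Let $l\leqslant l_*$ and $N=N(E_l)$. By (\ref{Nstar}) and Lemmas \ref{mix} and \ref{implement}, a polynomial $m$ brings the state before the measurement within any prescribed inverse polynomial distance of $\Pi_{E_l}/N$. Up to such an error in total variation, each outcome is therefore generated as follows: an index $j$ is drawn uniformly from $\{0,\dots,N-1\}$, and a number within $\eps t/10$ of $\lambda_j(H)$ is reported.

By Hoeffding's inequality, polynomially many repetitions ensure that every index occurs with a frequency within $1/(10N_*^2)$ of $1/N$, except with probability $t/(300\Lambda)$. Suppose this is the case. The outcomes below $t/4$ are exactly those with index $0$, and $N$ is the integer nearest to the reciprocal of their frequency. So the algorithm learns $N$. If $N\leqslant k$, it passes to the next stage.

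If $N>k$, which happens exactly when $l=l_*$, the algorithm outputs the empirical quantiles of the outcomes at the levels $(j+\frac12)/N$ for $j=1,\dots,k$, and stops. The cumulative frequencies of the indices are within $1/(10N)$ of their expectations. Hence, if the energies were measured exactly, the $j$-th of these quantiles would equal $\lambda_j(H)$, whatever the multiplicities. Moving each outcome by at most $\eps t/10$ moves each quantile by at most the same amount, which is less than $\eps\lambda_j(H)$.

The choice of $\theta$ fails with probability at most $1/100$, and so does the frequency estimate over all stages. The remaining errors can be made smaller than $1/100$ in total.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}

It suffices to achieve relative accuracy $C\eps$ for rational $\eps\leqslant1/10$.

\subsection*{From weights to graphs}

\begin{proof}[Proof of Theorem \ref{main2}]
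Put $t=\eps/n$ and $V=U+t|x|^2/2$. On $Q$ we have $0\leqslant V-U\leqslant\eps/8$, so by the min-max principle each eigenvalue changes by a factor between $e^{-\eps/8}$ and $e^{\eps/8}$. After $G$ is replaced by $G+1$, the hypotheses of Section 2 hold. By Lemma \ref{cap} we may assume that all $a_i\leqslant\alpha$, where $\alpha$ is polynomial in $n,k,G,1/\eps$.

Set $\Lambda=2\Lambda_0+1$, with $\Lambda_0$ from (\ref{apriori}). Take the largest dyadic $h$ for which
$$\sigma\leqslant c\,\eps\,(t/\Lambda)^{3/2},$$
where $c$ is a small absolute constant. Then $1/h$ is polynomially bounded. Let $\widetilde V$ be obtained from the oracle with precision $h$. By Lemma \ref{spectra},
$$|\lambda_j(H)-\lambda_j(V,a)|\leqslant\eps\lambda_j(V,a)\qquad\text{for }j\leqslant k.$$
Together with Lemma \ref{bochner} and (\ref{apriori}), this gives part (1) of the Assumption. Lemma \ref{HS} gives part (2) for $B_i=\sqrt{a_i}\,D_i$.

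The map $u\mapsto v=h^{n/2}e^{-\widetilde V/2}u$ is an isometry onto $\mathbb{C}^X$, the state space of $q=n\log_2(1/h)$ qubits. In these coordinates
$$B_iv(x)=\frac{\sqrt{a_i}}h\Big(e^{(\widetilde V(x+he_i)-\widetilde V(x))/2}\,v(x+he_i)-v(x)\Big)$$
if $x+he_i\in Q$, and $B_iv(x)=0$ otherwise. Thus $B_i$ has at most two nonzero entries in each row and column. They can be computed from the oracle, and $\|H\|\leqslant9n\alpha/h^2$.

It remains to prepare $\psi_0$, the unit vector proportional to $e^{-\widetilde V/2}$. We use a sequence of measurements, as in \cite{AT}. Fix a large integer $m$. For $0\leqslant l\leqslant m$, let $H_l$ be the graph Laplacian for the potential $(l/m)\widetilde V$, written in the corresponding coordinates on $\mathbb{C}^X$. Let $\psi^{(l)}$ be the positive unit vector in its kernel. Then $\psi^{(0)}$ is the uniform superposition and $\psi^{(m)}=\psi_0$. For $l\geqslant1$, Lemmas \ref{bochner} and \ref{spectra} apply to $(l/m)V$ with $lt/m$ in place of $t$, so that $\lambda_1(H_l)\geqslant t/2m$. Hence phase estimation can measure the projection onto $\psi^{(l)}$, at a cost which is also polynomial in $m$.

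The oscillation of $\widetilde V$ is at most $3G\sqrt n$. Therefore the ratios of corresponding entries of $\psi^{(l)}$ and $\psi^{(l-1)}$ lie between $\exp(\pm3G\sqrt n/2m)$. For $m\geqslant3G\sqrt n$ it follows that
$$\|\psi^{(l)}-\psi^{(l-1)}\|\leqslant\frac{3G\sqrt n}m,\qquad|\langle\psi^{(l)},\psi^{(l-1)}\rangle|^2\geqslant1-\frac{9G^2n}{m^2}.$$
Starting from $\psi^{(0)}$ and measuring these projections in order, we reach $\psi_0$ with probability at least $1-9G^2n/m$. So $\psi_0$ can be prepared with any inverse polynomial error at polynomial cost, and Theorem \ref{main3} completes the proof.
\end{proof}

\subsection*{From convex bodies to weights}

For a convex body $K$, let $\lambda_j(K,a)$ be the eigenvalues of the form $\sum_ia_i\int_K|\partial_if|^2dx$, defined on $H^1(K)$, in $L^2(K)$. We replace the boundary of $K$ by a steep convex potential.

\begin{lemma}\label{wall}
Suppose $B(r)\subset K\subset B(1/3)$ and $\eps\leqslant1/10$. Let $g(x)=\inf\{b>0:x\in bK\}$ and $U=M\max(g-1,0)$. Put
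$$\Lambda_1=\frac{4\pi^2(k+1)^2n^2}{r^2},\qquad\delta=\frac{\eps}{10(n+\sqrt{\Lambda_1})},$$
and assume that
$$M\geqslant\frac2\delta\log\frac{\sqrt{a_n}}{\delta r\eps}+\frac{n+\sqrt{2n\Lambda_1}}\eps.$$
Then for $1\leqslant j\leqslant k$,
$$(1-\eps)\lambda_j(K,a)\leqslant\lambda_j(U,a)\leqslant(1+3\eps)\lambda_j(K,a).$$
\end{lemma}

\begin{proof}
We work with real functions and with the weight $e^{-U}$. Write $\lambda=\lambda_j(K,a)$. We first check that
\begin{equation}\label{range}
1\leqslant\lambda\leqslant\Lambda_1.
\end{equation}
The lower bound follows from the Payne--Weinberger inequality $\lambda_1(K)\geqslant\pi^2/\operatorname{diam}(K)^2$ for convex bodies \cite{PW,Be}. For the upper bound, let $v(y)$ be the volume of the section $K\cap\{x_1=y\}$. Homotheties centered at the points $\pm re_1\in K$ show that
$$(1-|y|/r)^{n-1}v(0)\leqslant v(y)\leqslant(1+|y|/r)^{n-1}v(0)\qquad\text{for }|y|\leqslant r.$$
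So $v$ varies by a factor of at most $4$ on the interval $|y|\leqslant r/2n$. The first $k+1$ Dirichlet sine functions of this interval give (\ref{range}).

\emph{Upper bound for $\lambda_j(U,a)$.} Let $f$ be in the span of the first $j+1$ eigenfunctions on $K$, with $\int_Kf^2=1$. Put $b=1+2\delta$ and $\chi=\min(1,\max(b-g,0)/\delta)$, and define $F(x)=\chi(x)f(x/b)$. This function is supported in $bK\subset Q$ and belongs to $H^1(Q)$. We have $|\nabla\chi|\leqslant1/\delta r$, and $U\geqslant M\delta$ wherever $\nabla\chi\neq0$. Hence
$$\E(F)^{1/2}\leqslant b^{n/2}\Big(\sqrt\lambda+\frac{\sqrt{a_n}}{\delta r}e^{-M\delta/2}\Big)\leqslant e^{\eps/10}(1+\eps)\sqrt\lambda.$$
For $0<y\leqslant1$, the function $\mu(y)=\int_{yK}f^2$ satisfies
$$y\mu'(y)=\int_{yK}\operatorname{div}(xf^2)\,dx\leqslant n+\sqrt{\Lambda_1}.$$
Therefore
$$\|F\|^2\geqslant\int_Kf(x/b)^2dx\geqslant\mu(1/b)\geqslant1-(n+\sqrt{\Lambda_1})\log b\geqslant1-\eps/5.$$
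The min-max principle gives $\lambda_j(U,a)\leqslant(1+3\eps)\lambda\leqslant2\Lambda_1$.

\emph{Lower bound for $\lambda_j(U,a)$.} Let $F$ be a unit vector in the span of the first $j+1$ eigenfunctions for $(U,a)$. Almost everywhere, $x\cdot\nabla U=0$ in $K$ and $x\cdot\nabla U=Mg\geqslant M$ outside $K$. The flux of $xF^2e^{-U}$ through $\partial Q$ is nonnegative, so the divergence theorem gives
$$M\int_{Q\setminus K}F^2e^{-U}dx\leqslant\int_Q\big(nF^2+2F\,x\cdot\nabla F\big)e^{-U}dx\leqslant n+\sqrt{2n\Lambda_1}.$$
Thus $\int_KF^2\geqslant1-\eps$, while the energy of $F|_K$ is at most $\lambda_j(U,a)$. By the min-max principle, $(1-\eps)\lambda\leqslant\lambda_j(U,a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the ellipsoid method in the following form \cite[Theorems 4.3.2, 4.4.4 and 4.6.1]{GLS}. From a membership oracle for $K\in\mathcal{K}_n(R)$, in deterministic time polynomial in $n$ and $\log R$, one can find a rational point $z$ and a rational positive definite matrix $\Sigma$ such that
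$$z+\Sigma^{1/2}B\Big(\frac1{(n+1)\sqrt n}\Big)\subset K\subset z+\Sigma^{1/2}B(1).$$
The eigenvalues of $\Sigma$ then lie in $[1,4n^3R^2]$. Diagonalize $\Sigma$ to polynomially many bits, for instance by Jacobi's method. This gives rational matrices $O$ and $D=\operatorname{diag}(d_1\geqslant\cdots\geqslant d_n)$ such that $O^TO-1$ and $OD^2O^T-\Sigma$ have norm at most $c\eps$. Put $J=4OD$ and $K'=J^{-1}(K-z)$. Then
$$B(r)\subset K'\subset B(1/3),\qquad r=\frac1{9n^2}.$$
Moreover, $J^TJ$ lies between $16(1-\eps)D^2$ and $16(1+\eps)D^2$. By a change of variables in the Rayleigh quotient, $\lambda_j(K)$ agrees up to a relative error $C\eps$ with
$$(4d_1)^{-2}\lambda_j(K',a),\qquad a_i=d_1^2/d_i^2.$$

Apply Lemma \ref{wall} to $K'$. Since $\log a_n\leqslant C\log(nR)$, we can take $M$ polynomial in $n$, $k$, $1/\eps$ and $\log R$. The potential $U$ is convex and $(M/r)$-Lipschitz, and $U(0)=0$. It can be evaluated to any precision by bisection along a ray, using the membership oracle. This computation is deterministic, so it can be run reversibly in superposition. Theorem \ref{main2} now computes the numbers $\lambda_j(U,a)$, and hence the $\lambda_j(K)$, to relative accuracy $C\eps$ at polynomial cost.
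\end{proof}

We close with the example announced in the introduction.

\begin{example}\label{ex}
Let $n\geqslant3$, and let $\Omega$ be the open unit ball. For $\omega\in\{-1,1\}^n$, consider the union of two convex sets
$$\Omega_\omega=\Omega\cup\{x:|x|<2,\ \omega_ix_i>0\text{ for all }i\}.$$
The function $f=\min(1,2\max(|x|-1,0))$ has Dirichlet energy at most $4(3/4)^n|\Omega|$ on $\Omega_\omega$. It vanishes on $\Omega$ and equals $1$ on a set of volume at least $|\Omega|/2$, so its squared distance from the constants is at least $|\Omega|/3$. Hence $\lambda_1(\Omega_\omega)\leqslant12(3/4)^n$, whereas $\lambda_1(\Omega)\geqslant\pi^2/4$. A membership query reveals at most whether the sign vector of the queried point equals $\omega$. Distinguishing $\Omega$ from the sets $\Omega_\omega$ is therefore an unstructured search among $2^n$ items, which requires $c\,2^{n/2}$ quantum queries \cite{BBBV}.
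\end{example}

\end{document}
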